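\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\DD}{\mathrm D}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Delocalization and Universality for Arbitrary Variance Profiles:\\ the Thouless Criterion}
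\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be an $N\times N$ Hermitian matrix with independent centred entries whose variances form a stochastic matrix $S$. We view $S$ as an electrical network, and let $\cR$ be the largest effective resistance between the neighbourhood of a site and the whole network.

If $\cR\le(\log N)^{-C}$, we prove that the bulk eigenvectors of $H$ are completely delocalized, that the local semicircle law holds down to the scale $(\log N)^C/N$, and that the squared entries of the resolvent follow the diffusion profile of the random walk $S$. If $\cR\le N^{-\delta}$, we also prove quantum unique ergodicity and Wigner--Dyson statistics. No geometry or regularity of $S$ is assumed, and the entries need not be Gaussian. Thus one criterion covers band matrices in every dimension, expanders, and orbital models on any graph.

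The proof compares two Dirichlet forms by a matrix moment method. It uses neither Fourier analysis nor a hierarchy of resolvent chains.
\end{abstract}

\section{Introduction}

A symmetric stochastic matrix $S$ on a set of $N$ sites determines two objects. One is the random walk with transition probabilities $S_{xy}$. The other is a Hermitian random matrix $H$ with independent centred entries and \emph{variance profile} $\E|H_{xy}|^2=S_{xy}$. A constant profile gives a Wigner matrix. If the sites form a $d$-dimensional torus of side $L$ and the walk makes steps of length $W$, then $H$ is a \emph{random band matrix}, a standard model of the Anderson transition.

The physical picture of this transition goes back to Thouless \cite{Th}: a disordered sample has extended states when its classical resistance, in natural units, is small. Here the sample is the network with conductances $S_{xy}$. For band matrices its resistance $\cR$, defined in \eqref{R} below, has order
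\begin{equation}\label{band}
L/W^2\quad(d=1),\qquad W^{-2}\log(2L/W)\quad(d=2),\qquad W^{-d}\quad(d\ge3),
\end{equation}
and the condition $\cR\ll1$ reproduces the conjectured range of delocalization (see \cite{FM,LY}). But the criterion makes no reference to a lattice, and one expects it to hold for every profile.

For general profiles, the local semicircle law was proved in \cite{EYY,EKYY2} on spectral scales larger than $\max S_{xy}$. This shows only that an eigenvector is at least as spread out as a row of $S$. Going further has required geometry. In $d=1$, the equation for the diffusion profile introduced in \cite{EKYY} gave delocalization for $L\ll W^{5/4}$. He and Marcozzi \cite{HM} reached $L\ll W^{9/7}$ by Fourier analysis, and \cite{BYY} reached $L\ll W^{4/3}$. Yau and Yin \cite{YY} obtained the full range $L\ll W^2$ for Gaussian block matrices, and Erd\H os and Riabov \cite{ER} extended this to general one-dimensional models. The threshold is sharp by Drogin's localization theorem \cite{Dr}, and the critical window is described in \cite{GR}. For $d\ge2$, Gaussian block matrices with $W\ge L^\varepsilon$ were treated in \cite{DYYY2,DYYY3}, and Lai and Yang \cite{LY} reached $W\ge(\log N)^{1+\varepsilon}$ in $d=2$. Further lattice profiles appear in \cite{FYY1,FYY2}. These works rely on pointwise decay and smoothness estimates for the walk, which a general network does not satisfy. Profiles without geometry have been studied at the spectral edge \cite{LZ}.

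In this paper we prove the Thouless criterion in the bulk for all profiles, with a polylogarithmic loss for delocalization and a loss $N^\delta$ for the eigenvalue statistics. To our knowledge, both conclusions are new even for Gaussian weights on a general sparse expander.

The main object is the matrix $P_{xy}=|G_{xy}|^2$, where $G$ is the resolvent of $H$. As in \cite{SW,YY}, we increase the variance of $H$ from zero while moving the spectral parameter towards the real axis. Along this interpolation,
\begin{equation}\label{intro}
\partial_tP=PSP+\text{error},
\end{equation}
and without the error the solution is the Green function $(1-tS)^{-1}$ of the walk. The difficulty is that \eqref{intro} amplifies errors in all slow modes of $S$.

We handle this in two steps. First, by the Ward identity, $P$ is the matrix of conductances of a second, random network. Every error term in the equation for the Laplacian of this network is bounded by its Dirichlet form, and relative errors between Dirichlet forms are not amplified. The quadratic variation of the relative error is governed by the resistance. Second, closeness of the two Laplacians in operator norm forces the rows of $P$ to spread out. This gives the entrywise bounds on $G$ that the first step needs.

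Several ideas have precedents. The Laplacian given by the Ward identity, with errors measured in its energy norm, is used in the preprint \cite{OAI} on the Anderson model. Following a Laplacian as a matrix martingale is an idea from numerical linear algebra \cite{KS}. Lai and Yang \cite{LY} close their estimates with two resolvents and operator norms of resolvent blocks. Our deduction of universality from quantum unique ergodicity follows \cite{XYYY,YY}. The only substantial result that we quote is the universality of Dyson Brownian motion \cite{LSY}, at the very end.

\section{The main results}

Let $S$ be a symmetric $N\times N$ matrix with nonnegative entries and row sums equal to one. Let $H_{xy}=S_{xy}^{1/2}\zeta_{xy}$, where $\zeta_{yx}=\bar\zeta_{xy}$, the variables $(\zeta_{xy})_{x\le y}$ are independent, $\E\zeta_{xy}=0$ and $\E|\zeta_{xy}|^2=1$. No condition is placed on $\E\zeta_{xy}^2$, so real and complex matrices are both included. We assume that
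\begin{equation}\label{q}
|\zeta_{xy}|\le q\qquad\text{for a deterministic }q\ge(\log N)^2;
\end{equation}
see Remark \ref{trunc} for unbounded entries.

Let $1=\sigma_1\ge\dots\ge\sigma_N$ be the eigenvalues of $S$, with real orthonormal eigenvectors $\varphi_j$ and $\varphi_1$ constant. The \emph{resistance} of $S$ is
\begin{equation}\label{R}
\cR:=\max_{x,y}S_{xy}+\max_x\sum_{j\ge2}\frac{\sigma_j^2}{1-\sigma_j}\,\varphi_j(x)^2 .
\end{equation}
The sum is the least energy of a flow that carries the probability vector $s_x:=(S_{xy})_y$ to the uniform distribution.

Fix $\kappa>0$. Set $\cI:=[-2+\kappa,2-\kappa]$ if $\sigma_N\ge-1+\kappa$, and $\cI:=\{\kappa\le|E|\le2-\kappa\}$ otherwise. The second case removes the band centre for nearly bipartite profiles, where $H$ has an additional approximate symmetry. The spectral parameter $z=E+\ii\eta$ ranges over $\mathbf S:=\{E\in\cI,\ 0<\eta\le10\}$. We write $G(z)=(H-z)^{-1}$. The Stieltjes transform $\fm(z)$ of the semicircle density $\varrho$ satisfies $\fm+\fm^{-1}+z=0$, and on $\mathbf S$ we have $\im\fm\ge c$ and $1-|\fm|^2\asymp\eta$.

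The constants $C,c>0$ depend only on $\kappa$ unless stated otherwise. An event holds \emph{with high probability} if, for each $D>0$, it has probability at least $1-N^{-D}$ once $N$ is large. We identify a vector with the corresponding diagonal matrix when convenient, and $\|\cdot\|$ is the Euclidean or operator norm.

\subsection{Local semicircle law and delocalization}

Define
\[
K(z):=(1-|\fm|^2S)^{-1},\qquad \Phi(z)^2:=\max_{x,y}(SK)_{xy},\qquad \Lambda(z):=\max_{x,y}|G_{xy}-\fm\,\delta_{xy}| .
\]
Up to a constant, $\Phi^2$ is the maximum of the diffusion profile of \cite{EKYY,HM}. We have $SK=S+|\fm|^2S^2K$, the matrix $S^2K$ is positive semidefinite, and $1-|\fm|^2\sigma_j\ge(1-\sigma_j)/2$. Also, the rows of $SK$ sum to $(1-|\fm|^2)^{-1}$. Hence
\begin{equation}\label{Phi}
\max\Big\{\max_{x,y}S_{xy},\ \frac1{N(1-|\fm|^2)}\Big\}\le\Phi^2\le2\cR+\frac1{N(1-|\fm|^2)} .
\end{equation}

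\begin{theorem}[Local semicircle law]\label{local}
With high probability, $\Lambda(z)\le q^{30}\Phi(z)$ for all $z\in\mathbf S$ such that $\Phi(z)\le q^{-50}$.
\end{theorem}

Let $\lambda_i$ and $\mathbf u_i$ be the eigenvalues and normalized eigenvectors of $H$.

\begin{corollary}[Eigenvector delocalization]\label{deloc}
If $\cR\le q^{-101}$, then with high probability $\|\mathbf u_i\|_\infty^2\le2q^{101}/N$ for all $i$ with $\lambda_i\in\cI$.
\end{corollary}

\subsection{Diffusion profile}

\begin{theorem}[Diffusion profile]\label{diff}
With high probability, for all $z\in\mathbf S$ such that $\Phi(z)\le q^{-50}$,
\[
\eta\,\Big\|\big(|G_{xy}(z)|^2\big)_{x,y}-\frac{|\fm|^2}{1-|\fm|^2S}\Big\|\le C\,\Phi(z)^{1/25}.
\]
\end{theorem}

Both matrices have norm of order $1/\eta$. Thus $\eta|G_{xy}|^2$ acts on test functions as a multiple of the transition kernel of the walk $S$, stopped at a geometric time with mean of order $1/\eta$.

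\begin{remark}\label{trunc}
Suppose that instead of \eqref{q} the $\zeta_{xy}$ have uniformly subexponential tails, or that
\begin{equation}\label{mom}
\sup_{N,x,y}\E|\zeta_{xy}|^p<\infty\qquad\text{for every }p .
\end{equation}
Then the results above hold with $q=(\log N)^2$, or with $q=N^\varepsilon$ for any fixed $\varepsilon>0$, respectively. Indeed, truncating $\zeta_{xy}$ at $q/3$ and restoring its mean and variance changes $H$ by at most $N^{-D}$ in norm, with high probability, for every $D$.
\end{remark}

\subsection{Quantum unique ergodicity and universality}

In the next two theorems we assume \eqref{mom} instead of \eqref{q}, and
\begin{equation}\label{poly}
\cR\le N^{-\delta}\qquad\text{for some fixed }\delta\in(0,1).
\end{equation}

\begin{theorem}[Quantum unique ergodicity]\label{QUE}
Fix $0<\varepsilon<\delta/8$. Let $E\in\cI$, and let $f$ be a deterministic real vector with $\sum_xf_x=0$, $\|f\|_1\le2$ and $\|f\|_\infty\le N^{-\delta}$. Then for large $N$, uniformly in $E$ and $f$,
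\[
\E\sum_{i,j:\ |\lambda_i-E|,\,|\lambda_j-E|\le N^{-1+\varepsilon}}\big|N\langle\mathbf u_i,f\mathbf u_j\rangle\big|^2\le N^{3\varepsilon-\delta/16}.
\]
\end{theorem}

In particular, given any set $B$ of at least $N^\delta$ sites, with probability $1-o(1)$ each eigenvector with eigenvalue near $E$ puts mass $(1+o(1))|B|/N$ on $B$.

\begin{theorem}[Bulk universality]\label{univ}
Suppose that $H$ is real, or that $\E\zeta_{xy}^2=0$ for $x\ne y$. For every fixed $E\in\cI$, the correlation functions of the points $N\varrho(E)(\lambda_i-E)$ converge vaguely to the bulk limits for the GOE or the GUE, respectively.
\end{theorem}

\subsection{Examples}

\begin{itemize}
\item[(a)] \emph{Band matrices.} For the profiles of \cite{HM}, Fourier transformation of \eqref{R} gives \eqref{band}. With subexponential entries, the bulk is therefore delocalized for $W^2\ge L(\log L)^C$ in $d=1$ and for $W\ge(\log L)^C$ in $d\ge2$.
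\item[(b)] \emph{Expanders.} We always have $\cR\le3\max S_{xy}/(1-\sigma_2)$. So independent signs or Gaussian weights on any regular expander give delocalization if the degree is at least $(\log N)^C$, and universality if it is at least $N^\delta$.
\item[(c)] \emph{Orbital models.} Take a symmetric random walk on any graph, for instance a fractal, and let $R$ be the largest effective resistance between two vertices. Replace each vertex by $n$ sites. Then $\cR\le(1+R)/n$, so $n\ge(1+R)(\log N)^C$ orbitals suffice.
\item[(d)] \emph{Rough profiles.} If $S'\ge cS$ entrywise and $\max S'_{xy}\le C\max S_{xy}$, then $\cR(S')\le C'\cR(S)$. To see this, carry a probability vector $\mu$ first to $S\mu$, with energy at most $2\|\mu\|_\infty$, and then to the uniform distribution, with energy at most $\cR(S)$. Apply this to the rows of $S'$ and use $1-S'\ge c(1-S)$.
\end{itemize}

\begin{remark}
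By \cite{Dr}, the criterion is sharp in $d=1$ up to logarithmic factors. Some logarithmic loss in Theorem \ref{local} is unavoidable, since the entrywise law fails in $d=2$ for $W\le(\log N)^{1-\varepsilon}$ \cite{LY}. Our exponents are not optimized, and for two-dimensional Gaussian block matrices those of \cite{LY} are better. We do not treat bounded band width, and we prove no converse for general profiles.
\end{remark}

\section{Preliminaries}

Fix $z\in\mathbf S$ with $\Phi=\Phi(z)\le q^{-50}$. Set $t_*:=|\fm|^2$ and $m:=\fm/|\fm|$. For $0\le t\le t_*$ define
\[
z_t:=-m^{-1}-tm,\qquad \ell:=\frac1{1-t},\qquad \eta_t:=\im z_t=\frac{\im m}{\ell},\qquad K\equiv K_t:=(1-tS)^{-1}.
\]
By \eqref{Phi} we have $\ell\le N$. Now $\fm^2$ is close to $1$ only for $z$ near $\pm2$, and close to $-1$ only for $z$ near $0$. So the definition of $\cI$ gives
\begin{equation}\label{stab}
\im m\ge c,\qquad \|(1-tm^2S)^{-1}\|\le C\qquad(0\le t\le t_*).
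\end{equation}
Sections 4 to 7 use nothing else about $m$ and $t_*$, with $\Phi^2=\max(SK_{t_*})_{xy}$.

For a Hermitian matrix $X$ we now write $G=(X-z_t)^{-1}$ and $\Lambda=\max|G_{xy}-m\delta_{xy}|$. Along $X=\sqrt tH$, the matrix $G$ runs from $m$ to $t_*^{-1/2}G(z)$. We set
\[
P_{xy}:=|G_{xy}|^2,\qquad T:=SP,\qquad \Pi_{xy}:=G_{xy}G_{yx},\qquad \pi_a(x):=P_{ax}+P_{xa}.
\]
The Ward identity $GG^*=G^*G=\im G/\eta_t$ shows that
\begin{equation}\label{ward}
r_x:=\sum_yP_{xy}=\sum_yP_{yx}=\frac{\im G_{xx}}{\eta_t}.
\end{equation}

Let $H'$ be an independent copy of $H$, with expectation $\E'$. For a smooth function $F(t,X)$, let $\nabla F$ be its derivative in the direction $H'$, and put
\[
\cA F:=\partial_tF+\tfrac12\E'\nabla^2F=\partial_tF+\frac12\sum_{a,b}S_{ab}\partial_{ab}\partial_{ba}F+\frac12\sum_{a,b}\tau_{ab}\partial_{ab}^2F .
\]
Here $\partial_{ab}$ is the complex derivative in the entry $X_{ab}$, with $G^*$ read as $(X-\bar z_t)^{-1}$, and $\tau_{ab}:=\mathbf 1(a\ne b)\,\E H_{ab}^2$. We have $\cA(FF')=(\cA F)F'+F\cA F'+\E'\nabla F\,\nabla F'$ and
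\begin{equation}\label{AG}
\cA G=G\,\Xi\,G,\qquad \Xi:=\cS[G]-m,\qquad \cS[A]_{ab}:=\E'(H'AH')_{ab}=\delta_{ab}\sum_cS_{ac}A_{cc}+\tau_{ab}A_{ba}.
\end{equation}
We often use $\E'\|\sum H'_{ab}\alpha_{ab}\|^2\le2\sum S_{ab}\|\alpha_{ab}\|^2$ for deterministic vectors $\alpha_{ab}$.

Let $h:=q\max S_{xy}^{1/2}\le q\Phi$. For a pair $e=\{a,b\}$, an \emph{$e$-modification} of $X$ is a Hermitian matrix obtained by changing $X_{ab}$ and $X_{ba}$ by at most $2h$. We write $S_e=S_{ab}$, and $\DD_e^k$ for any $k$-th derivative in Hermitian directions of unit norm supported on these entries.

\begin{lemma}[Second-order expansion]\label{cum}
For smooth $F$,
\[
\frac{d}{dt}\E F(t,\sqrt tH)=\E\,\cA F+O\Big(h\sum_eS_e\,\E\sup|\DD_e^3F|\Big),
\]
where the supremum is over the $e$-modifications of $\sqrt tH$ and over the directions.
\end{lemma}

\begin{proof}
Write $H=\sum_eH^e$, where $H^e$ is supported on $e$. The left side equals $\E\partial_tF+\frac1{2\sqrt t}\sum_e\E\,\DD F[H^e]$. Expand $\DD F$ to first order around $\sqrt t(H-H^e)$, which is independent of $H^e$. The constant term has mean zero. The linear term gives the part of $\cA$ belonging to $e$, evaluated at $\sqrt t(H-H^e)$. The remainder, and the error from moving the base point back to $\sqrt tH$, are bounded by third derivatives. Here we first take the supremum over all values of the entry with modulus at most $h$, which does not depend on $H^e$, and then use $\E\|H^e\|^3\le hS_e$.
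\end{proof}

\begin{lemma}\label{basic}
Suppose $\max S_{xy}^{1/2}\le\Psi\le1/10$ and $\Lambda\le3\Psi$. Then
\begin{gather}
r_x=\ell(1+O(\Psi)),\qquad \|G\|\le C\ell,\qquad \|\Xi\|\le C\Psi,\qquad \sum_bS_{ab}\pi_b(x)\le C\Psi^2,\label{b1}\\
\|s_a^{1/2}G\|^2\le C\Psi\ell,\qquad \E'|(GH'B)_{xy}|^2\le C\Psi^2\|Be_y\|^2\label{b2}
\end{gather}
for any matrix $B$, and \eqref{b2} also holds for $G^*$. The resolvent $G'$ of an $e$-modification satisfies
\begin{equation}\label{mod}
G'=G+\sum_{c,c'\in e}O(h)\,Ge_ce_{c'}^*G ,
\end{equation}
with scalar coefficients.
\end{lemma}

\begin{proof}
The bounds \eqref{b1} follow from \eqref{ward} and, for $\Xi$, from the Schur test. By the Ward identity, $\|s_a^{1/2}G\|^2\le\|s_a^{1/2}Gs_a^{1/2}\|_{\HS}/\eta_t\le C\Psi\ell$. The expectation in \eqref{b2} is at most $2\sum S_{ab}P_{xa}|B_{by}|^2$. Finally, \eqref{mod} is the resolvent identity for a perturbation of rank at most two, as the entries of $G$ are bounded.
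\end{proof}

\section{Self-consistent equation for $P$ and Dirichlet form analysis}

We compare the Laplacian $\cL:=\diag(r)-P$ with its expected value $\ell-K$. Set
\[
\Delta:=\ell-K-\cL=P-K+\diag(\ell-r).
\]
We measure $\Delta$ with the positive definite weight
\begin{equation}\label{Q}
Q:=\ell^{-1}(1-tS)K_{t_*}=\ell^{-1}\big(1+(t_*-t)SK_{t_*}\big),\qquad Z:=Q^{1/2}\Delta Q^{1/2}.
\end{equation}
From the first expression and $1-t_*\sigma\ge(1-\sigma)/2$ for $\sigma\in[-1,1]$, we get
\begin{equation}\label{Q1}
Q^{-1}\le2\ell,\qquad \ell-K\le2Q^{-1},\qquad \ell(1-S)\le4Q^{-1}.
\end{equation}
The second expression gives
\begin{equation}\label{Q2}
\langle\xi,Q\xi\rangle\le\ell^{-1}\|\xi\|^2+\ell^{-2}\Phi^2\|\xi\|_1^2 .
\end{equation}
This is where the resistance enters. Finally, let $J:=\frac12(\ell-SK)$, which is positive semidefinite.

\begin{proposition}\label{dir}
Suppose $\Phi\le\Psi\le1/10$, $\Lambda\le3\Psi$ and $\|Z\|\le1$. Then:
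\begin{itemize}
\item[(i)] $\|\cA Z+JZ+ZJ\|\le C\ell(\Psi+\|Z\|^2)$.
\item[(ii)] $\|\E'\nabla Z\,\nabla Z^*\|+\|\E'\nabla Z^*\nabla Z\|\le C\ell\Psi^2$.
\item[(iii)] There are matrices $\Gamma_e\ge0$ with $\|\Gamma_e\|\le C$ and $\|\sum_eS_e\Gamma_e\|\le C\ell$ such that, for $1\le k\le3$ and at every $e$-modification of $X$,
\[
|\langle\phi,\DD_e^kZ\,\psi\rangle|\le C\|\Gamma_e^{1/2}\phi\|\,\|\Gamma_e^{1/2}\psi\| .
\]
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to test against real vectors $u=Q^{1/2}\phi$ and $v=Q^{1/2}\psi$. Write $\|u\|_*^2:=\langle u,Q^{-1}u\rangle$ and $\cE_a(u):=\sum_x\pi_a(x)(u_x-u_a)^2$. Then $\sum_a\cE_a(u)=4\langle u,\cL u\rangle$. So \eqref{Q1} and $\|Z\|\le1$ give
\begin{equation}\label{energy}
\sum_a\cE_a(u)+\ell\sum_{a,b}S_{ab}(u_a-u_b)^2\le C\|u\|_*^2 .
\end{equation}
Consider
\[
F:=\langle u,\cL v\rangle=\frac1{2\ii\eta_t}\tr uv(G-G^*)-\tr uGvG^* .
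\]
For every $X$, this is unchanged when constants are added to $u$ and $v$. Hence, when differentiating in the entry $e=\{a,b\}$, we may replace $u,v$ by $\tilde u=u-\bar u$ and $\tilde v=v-\bar v$, with constants $\bar u,\bar v$ that depend on $e$.

\medskip\noindent\textbf{Step 1. Proof of (iii).}
Let $\pi_e:=\pi_a+\pi_b$. Each term of a derivative of $F$ in the entry $e$ is a product of entries of $G$ and $G^*$ with one of
\begin{equation}\label{chains}
\eta_t^{-1}(G^\#\tilde u\tilde vG^\#)_{cc'},\qquad (G\tilde vG^*\tilde uG)_{cc'},\qquad (G^*\tilde uG\tilde vG^*)_{cc'},\qquad (G\tilde vG^*)_{cc'}(G^*\tilde uG)_{c''c'''}.
\end{equation}
Here $G^\#\in\{G,G^*\}$ and all indices lie in $e$. By Cauchy--Schwarz and \eqref{b1}, each expression in \eqref{chains} is at most
\begin{equation}\label{chainbd}
C\ell\,\|\pi_e^{1/2}\tilde u\|\,\|\pi_e^{1/2}\tilde v\| .
\end{equation}
By \eqref{mod} the same bound, with the same $\pi_e$, holds at each $e$-modification.

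Choose $\bar u,\bar v$ to be the $\pi_e$-weighted means, and define $\Gamma_e$ by $\langle\phi,\Gamma_e\phi\rangle:=\ell\min_{\bar u}\|\pi_e^{1/2}(u-\bar u)\|^2$. This is a quadratic form, and the derivative bound follows. Taking $\bar u=0$ and using \eqref{Q2}, we get
\[
\|\Gamma_e\|\le\ell\,\|\pi_e^{1/2}Q\pi_e^{1/2}\|\le\|\pi_e\|_\infty+\ell^{-1}\Phi^2\|\pi_e\|_1\le C .
\]
Taking $\bar u=u_a$, we get from \eqref{energy}
\begin{equation}\label{sumE}
\sum_{a,b}S_{ab}\|\pi_e^{1/2}(u-u_a)\|^2\le C\sum_{a,b}S_{ab}\big(\cE_a(u)+\cE_b(u)+\ell(u_a-u_b)^2\big)\le C\|u\|_*^2 ,
\end{equation}
which bounds $\sum_eS_e\Gamma_e$.

\medskip\noindent\textbf{Step 2. Proof of (ii).}
Take $\bar u=u_a$ and $\bar v=0$. Then $\partial_{ab}F=\sum_x\xi_x^{ab}v_x$, where
\[
\xi_x^{ab}=-\frac{\tilde u_x}{2\ii\eta_t}\big(G_{bx}G_{xa}-G^*_{bx}G^*_{xa}\big)+G_{bx}(G^*\tilde uG)_{xa}+(G^*\tilde uG)_{bx}G^*_{xa}.
\]
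In the last term write $\tilde u=(u-u_b)+(u_b-u_a)$ and use the Ward identity. This gives
\[
|\xi_x^{ab}|\le C\pi_b(x)^{1/2}y_x^a+C\pi_a(x)^{1/2}y_x^b+C\ell|u_a-u_b|\,\big(\pi_a(x)\pi_b(x)\big)^{1/2},
\]
where
\[
y_x^c:=\ell|u_x-u_c|\pi_c(x)^{1/2}+|(G^*(u-u_c)G)_{xc}|,\qquad \|y^c\|^2\le C\ell^2\cE_c(u).
\]
For $a\ne b$ we have $\sum_x\pi_a(x)\pi_b(x)\le C\Psi^2\ell$. Using also the last bound of \eqref{b1}, $\|\pi_a\|_1\le C\ell$ and \eqref{energy}, we obtain
\[
\sum_{a,b}S_{ab}\|\xi^{ab}\|^2\le C\Psi^2\ell^2\|u\|_*^2,\qquad \sum_{a,b}S_{ab}\|\xi^{ab}\|_1^2\le C\ell^3\|u\|_*^2 .
\]
By \eqref{Q2},
\[
\E'\|\nabla Z^*\phi\|^2\le2\sum_{a,b}S_{ab}\langle\xi^{ab},Q\xi^{ab}\rangle\le C\ell\Psi^2\|\phi\|^2 .
\]
Replacing $X$ by its transpose replaces $Z$ by $Z^*$, which gives the other bound.

\medskip\noindent\textbf{Step 3. Proof of (i).}
We write $\approx$ for equality up to $C\Psi\ell\|u\|_*\|v\|_*$.

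First consider $\sum\tau_{ab}\partial_{ab}^2F$, with $\bar u=u_a$ and $\bar v=v_a$. The terms that contain a factor $G_{ba}$ or $G^*_{ba}$ are $\approx0$ by \eqref{chainbd} and \eqref{sumE}. The only other term is a multiple of $(G\tilde vG^*)_{ba}(G^*\tilde uG)_{ba}$. By \eqref{b2},
\[
\sum_bS_{ab}|(G\tilde vG^*)_{ba}|^2\le C\Psi\ell\,\cE_a(v),
\]
and likewise for $u$. So this term is $\approx0$ too.

The rest of $\cA$ maps $P_{xy}$ to
\[
(PSP)_{xy}+2\re\sum_aw_a\bar G_{xy}G_{xa}G_{ay},\qquad w_a:=\sum_bS_{ab}G_{bb}-m .
\]
Since $F=\sum_{x,y}P_{xy}u_x(v_x-v_y)$, it follows that
\begin{equation}\label{AF}
\cA F\approx\sum_{a,b,x,y}S_{ab}P_{xa}P_{by}\,u_x(v_x-v_y)+2\re\sum_aw_a\big(GG^*u\tilde vG-G\tilde vG^*uG\big)_{aa},
\end{equation}
where $\tilde v=v-v_a$. In both sums we split $u=\tilde u+u_a$.

The $\tilde u$-part of the second sum is at most $C\Psi\ell\sum_a(\cE_a(u)\cE_a(v))^{1/2}\approx0$. The $\tilde u$-part of the first sum equals
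\begin{equation}\label{part1}
\sum_{a,x}(Sr)_aP_{xa}(u_x-u_a)(v_x-v_a)-\sum_{a,b}S_{ab}(\cL^\top u)_a\big[r_b(v_a-v_b)+(\cL v)_b\big].
\end{equation}
For the $u_a$-parts, the Ward identity gives
\[
(GG^*vG-GvG^*G)_{aa}=\frac{(Pv-P^\top v)_a}{2\ii\eta_t},\qquad \frac{\im w_a}{\eta_t}=(Sr)_a-\ell .
\]
Therefore the two $u_a$-parts add up to
\[
\sum_au_a\Big[(Sr)_a(P^\top v)_a-r_a(SPv)_a+\big((Sr)_a-\ell\big)(Pv-P^\top v)_a\Big].
\]
The terms containing $(Sr)_a(P^\top v)_a$ cancel. Inserting $P=\diag(r)-\cL$, we are left with
\begin{equation}\label{part2}
\frac12\sum_{a,b}S_{ab}r_ar_b(u_a-u_b)(v_a-v_b)-\sum_{a,b}S_{ab}r_b(u_a-u_b)(\cL v)_a+\ell\langle u,(\cL-\cL^\top)v\rangle .
\end{equation}

In \eqref{part1} and \eqref{part2}, each term with a factor $r$ contains a difference of $u$ and a difference of $v$. By Cauchy--Schwarz, $\|\cL v\|^2+\|\cL^\top v\|^2\le C\ell\sum_a\cE_a(v)$. So by \eqref{energy} we may replace these factors $r$ by $\ell$. The result is
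\begin{align*}
\cA F&\approx\big\langle u,\big[\ell(\cL+\cL^\top)-\ell\cL(1-S)-\cL S\cL+\ell^2(1-S)-\ell(1-S)\cL+\ell(\cL-\cL^\top)\big]v\big\rangle\\
&=\big\langle u,\big[\ell^2-(\ell-\cL)S(\ell-\cL)\big]v\big\rangle .
\end{align*}
Now $\ell-\cL=K+\Delta$, $\partial_t\ell=\ell^2$ and $\partial_tK=KSK$. Hence
\[
\langle u,(\cA\Delta)v\rangle\approx\langle u,(KS\Delta+\Delta SK+\Delta S\Delta)v\rangle .
\]
Since $\partial_tQ^{1/2}=-(J+SK)Q^{1/2}$, the terms $KS\Delta+\Delta SK$ cancel in $\cA Z$. Finally, $\|Q^{1/2}\Delta S\Delta Q^{1/2}\|\le2\ell\|Z\|^2$ by \eqref{Q1}.
\end{proof}

\section{Proofs of the main results}

Set
\[
\beta:=q^{23}\Phi,\qquad \Psi:=q^5\beta\le q^{-22},\qquad M:=1-tm^2S .
\]
We follow the family $\mathcal Y$ of \emph{observables}
\begin{equation}\label{obs}
q^2Z,\qquad \frac{q^2}{\ell}M(\Pi-m^2M^{-1})M,\qquad \frac{Te_y}{\beta\sqrt\ell},\qquad \frac{T^\top e_x}{\beta\sqrt\ell},\qquad \frac{T_{xy}}{(q\beta)^2}\qquad(1\le x,y\le N).
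\end{equation}
The second one is needed only in Section 8. Each observable $Y$ is identified with the Hermitian matrix $\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$, which has the same norm. Let
\[
\cG_t:=\big\{X:\ \Lambda\le3\Psi\text{ and }\|Y\|\le2\text{ for all }Y\in\mathcal Y\big\}.
\]
The first ingredient says that on $\cG_t$ all observables move slowly.

\begin{proposition}\label{slow}
Let $X\in\cG_t$ and $Y\in\mathcal Y$. Then:
\begin{itemize}
\item[(i)] $\|\cA Y+J_YY+YJ_Y\|\le C\ell/q$ for some $J_Y\ge0$.
\item[(ii)] $\|\E'(\nabla Y)^2\|\le C\ell/q^2$.
\item[(iii)] There are matrices $\Gamma_e\ge0$ with $\|\Gamma_e\|\le Cq^8$ and $\|\sum_eS_e\Gamma_e\|\le Cq^{-20}\ell/\Phi$ such that, for $1\le k\le3$ and at every $e$-modification of $X$, we have $\DD_e^kY=\Gamma_e^{1/2}B\,\Gamma_e^{1/2}$ with $\|B\|\le C$.
\end{itemize}
\end{proposition}

\begin{proof}
See Section 6.
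\end{proof}

The second ingredient is a standard comparison between $\Lambda$ and $T$, in the spirit of \cite{EKYY,HM}.

\begin{lemma}\label{gap}
For each $t$ and $X=\sqrt tH$, with high probability $X\in\cG_t$ implies $\Lambda\le\Psi/4$.
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

Together they show that the interpolation never leaves $\cG_t$.

\begin{proposition}\label{main}
At $t=t_*$ and $X=\sqrt{t_*}H$, with high probability $\Lambda\le2\Psi$ and $\|Y\|\le1$ for all $Y\in\mathcal Y$.
\end{proposition}

\begin{proof}
See Section 7.
\end{proof}

We record that on $\cG_t$, by \eqref{Q1}, \eqref{b1} and \eqref{stab},
\begin{equation}\label{op}
\|P-K\|\le C\ell q^{-2},\qquad \|\Pi-m^2M^{-1}\|\le C\ell q^{-2}.
\end{equation}

\subsection{Proof of Theorems \ref{local} and \ref{diff}}

For fixed $z$, Proposition \ref{main} gives $\Lambda(z)\le2q^{28}\Phi$. Assumption \eqref{q} remains true if $q$ is increased to $\Phi^{-1/50}$. With this choice, \eqref{op} gives $\|P-K\|\le C\Phi^{1/25}/\eta$ at time $t_*$, and we have $|G_{xy}(z)|^2=|\fm|^2P_{xy}$. By \eqref{Phi}, the admissible $z$ have $\eta\ge c/N$, where all these quantities are Lipschitz in $z$ with constant $N^C$. A union bound over a net completes the proof. \qed

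\subsection{Proof of Corollary \ref{deloc}}

Take $\eta=q^{101}/N$, which is at most $1$ because $\cR\ge1/N$. By \eqref{Phi}, $\Phi^2\le Cq^{-101}\le q^{-100}$. Hence $|\mathbf u_i(x)|^2\le\eta\im G_{xx}(\lambda_i+\ii\eta)\le2\eta$. \qed

\section{Proof of Proposition \ref{slow}}

For $Y=q^2Z$ all three claims follow from Proposition \ref{dir}, because $\|Z\|\le2q^{-2}$, $\Psi\le q^{-22}$ and $\Phi\le q^{-50}$.

\subsection{The observable built from $\Pi$}

For vectors $u,v$ we have $u^\top\Pi v=\tr uGvG$. By \eqref{AG},
\[
u^\top(\cA\Pi-\Pi S\Pi)v=\tr\Xi\,(GvGuG+GuGvG)+\sum_{a,b}\tau_{ab}(GuG)_{ba}(GvG)_{ba}.
\]
Since $\|uG\|_{\HS}^2\le C\ell\|u\|^2$, the bounds \eqref{b1} and \eqref{b2} show that this is at most $C\Psi\ell^2\|u\|\|v\|$. The matrix $m^2M^{-1}$ solves $\partial_t\Pi=\Pi S\Pi$, and conjugation by $M$ removes the terms linear in $\Pi-m^2M^{-1}$. By \eqref{op}, we get $\|\cA Y+\ell Y\|\le C\ell(q^{-2}+q^2\Psi)$. This is (i).

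With $B=GvG$ we have $(\nabla\Pi\,v)_x=-(GH'B+BH'G)_{xx}$. So \eqref{b2} gives
\[
\E'\|\nabla\Pi\,v\|^2\le C\Psi^2\|B\|_{\HS}^2\le C\Psi^2\ell^3\|v\|^2 .
\]
As $\Pi$ is symmetric, (ii) follows.

Exactly as in \eqref{chainbd}, but without subtracting constants, $|\DD_e^k\tr uGvG|\le C\ell\|\pi_e^{1/2}u\|\|\pi_e^{1/2}v\|$. So (iii) holds with $\Gamma_e=q^2(M^*\pi_eM+M\pi_eM^*)$ on both blocks.

\subsection{The observables built from $T$}

By \eqref{AG} and Cauchy--Schwarz,
\begin{equation}\label{AT}
|\cA T_{xy}|\le2(T^2)_{xy}+C\Psi\,\|s_x^{1/2}G\,\Xi\,Ge_y\|,\qquad \E'(\nabla T_{xy})^2\le8\,T_{xy}(T^2)_{xy}.
\end{equation}
By Lemma \ref{basic}, the last term of the first bound is at most $C\Psi^{5/2}\ell$. Its $\ell^2$-norm in $x$ is $C\Psi\|G\Xi Ge_y\|$, and its $\ell^2$-norm in $y$ is $C\Psi\|s_x^{1/2}G\Xi G\|_{\HS}$. Both are at most $C\Psi^2\ell^{3/2}$.

\emph{Rows and columns.} Let $\theta$ be a column or a row of $T$. The corresponding column or row of $T^2$ is $\theta'=T\theta$ or $\theta'=T^\top\theta$. We have $\|\theta\|_1\le C\ell$ and $\|\theta\|\le2\beta\sqrt\ell$. The entries of $SK_t$ are nonnegative and increase with $t$, so
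\[
\|SK\theta\|^2\le\|SK\theta\|_\infty\|SK\theta\|_1\le C\Phi^2\ell^3 .
\]
Together with \eqref{op}, this gives the spreading estimate
\[
\|\theta'\|\le C\Phi\ell^{3/2}+C\ell q^{-2}\|\theta\|\le Cq^{-2}\beta\ell^{3/2}.
\]
For $Y=\theta/(\beta\sqrt\ell)$, we conclude from \eqref{AT} that
\[
\|\cA Y+\tfrac\ell2Y\|\le C\ell(q^{-2}+q^5\Psi),\qquad \|\E'(\nabla Y)^2\|\le\frac{8\|\theta\|\|\theta'\|}{\beta^2\ell}\le C\ell q^{-2}.
\]

\emph{Entries.} By Cauchy--Schwarz, $(T^2)_{xy}\le4\beta^2\ell$. For $Y=T_{xy}/(q\beta)^2$, \eqref{AT} therefore gives $\|\cA Y\|\le C\ell(q^{-2}+q^8\Psi^{1/2})$ and $\|\E'(\nabla Y)^2\|\le C\ell q^{-2}$. This proves (i) and (ii).

\emph{Higher derivatives.} For $e=\{a,b\}$ let $\mu_x^2:=T_{xa}+T_{xb}$ and $\nu_y^2:=P_{ay}+P_{by}$. By \eqref{mod}, at every $e$-modification,
\[
|\DD_e^kT_{xy}|\le\gamma_{xy}^e:=C\big(T_{xy}^{1/2}\mu_x\nu_y+\mu_x^2\nu_y^2\big).
\]
We have $T_{xy}^{1/2}+\mu_x\le C\Psi$ and $\nu_y\le C$. Moreover, each of
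\[
\sum_x\mu_x^2,\qquad \sum_y\nu_y^2,\qquad \sum_eS_e\mu_x^2,\qquad \sum_eS_e\nu_y^2,\qquad \sum_xT_{xy},\qquad \sum_yT_{xy}
\]
is at most $C\ell$. Let $\gamma^e$ be the $\ell^2$-norm of a given row or column of $(\gamma^e_{xy})$. Cauchy--Schwarz yields
\[
\gamma_{xy}^e\le C\Psi^2,\qquad \sum_eS_e\gamma_{xy}^e\le C\Psi\ell,\qquad \gamma^e\le C\Psi\sqrt\ell,\qquad \sum_eS_e\gamma^e\le C\ell^{3/2}.
\]
Let $\Gamma_e$ be the identity times $\gamma^e_{xy}/(q\beta)^2$ or $\gamma^e/(\beta\sqrt\ell)$, respectively. Then $\|\Gamma_e\|\le Cq^8$ and $\|\sum_eS_e\Gamma_e\|\le Cq^3\ell/\beta$, which is (iii). \qed

\section{Proof of Proposition \ref{main}}

We need a trace inequality.

\begin{lemma}\label{word}
Let $Y$ be Hermitian, $0\le\Gamma\le b$ and $\|B_i\|\le1$. For $k\ge1$ and integers $j_i\ge0$ with sum $j$,
\[
\Big|\tr\prod_{i=1}^kY^{j_i}\Gamma^{1/2}B_i\Gamma^{1/2}\Big|\le b^{k-1}\tr(|Y|^j\Gamma).
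\]
\end{lemma}

\begin{proof}
We may take $b=1$ and $j>0$. Apply H\"older's inequality for Schatten norms to the factors $\Gamma^{1/2}Y^{j_i}\Gamma^{1/2}$, with exponents $p_i=j/j_i$. The $p_i$-norm of such a factor does not decrease when $Y$ is replaced by $|Y|$. Jensen's inequality in an eigenbasis of $\Gamma^{1/2}|Y|^{j_i}\Gamma^{1/2}$, together with $\Gamma\le1$, gives $\tr(\Gamma^{1/2}|Y|^{j_i}\Gamma^{1/2})^{p_i}\le\tr(|Y|^j\Gamma)$.
\end{proof}

Fix a large $D$ and let $p:=\lceil D\log N\rceil$, so that $p/q\to0$. Define
\[
V:=\sum_{Y\in\mathcal Y}\tr Y^{2p},\qquad U:=\sum_{x,y}\Big(\frac{|G_{xy}-m\delta_{xy}|}{\Psi}\Big)^{2p},\qquad F:=1-(1-\chi(V))\,\tilde\chi(U).
\]
Here $\chi,\tilde\chi:[0,\infty)\to[0,1]$ are smooth. The function $\chi$ is concave, with $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$, while $\tilde\chi=1$ on $[0,1]$ and $\tilde\chi=0$ on $[2,\infty)$. If $F<1$, the conclusion of the proposition holds. So it suffices to show that $\E F$ is small at time $t_*$.

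Put $\hat Y:=Y^{2p}+4^{-2p}$, so that $|Y|^{2p-j}\le4^j\hat Y$ and $\sum_Y\tr\hat Y\le V+N^{-D}$. At $t=0$ we have $U=0$, $Z=0$, $\Pi=m^2$ and $T=S$. Hence $\|Y\|\le1/4$ for all $Y$, and $F\le CN^{-D}$.

\medskip\noindent\textbf{Step 1. Reduction to $\cG_t$.}
The derivatives of $F$ vanish outside $\{U\le2,\ V\le1\}\subset\cG_t$. Those of order at most three are bounded by $N^C$, with $C$ independent of $D$. In Lemma \ref{cum} we may therefore restrict to the event that some modification of $X=\sqrt tH$ lies in $\{U\le2,\ V\le1\}$.

Apply \eqref{mod} and Proposition \ref{slow}(iii) at that modification. They show that returning to $X$ changes $\Lambda$ by $O(h)$ and each $Y$ by $O(hq^8)=o(1/p)$. Thus $X\in\cG_t$, and $V(X)\le C$ by Weyl's inequality. By Lemma \ref{gap}, outside an event of negligible probability we even have $\Lambda\le\Psi/4$. Then $U<1$ at all modifications of $X$, so that $F=\chi(V)$ there. Also $V(X)\le CF(X)$.

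\medskip\noindent\textbf{Step 2. The generator.}
For Hermitian $B$ and $0\le j\le2p-2$, diagonalizing $Y$ gives $\tr(Y^jBY^{2p-2-j}B)\le\tr(Y^{2p-2}B^2)$. Moreover, $\tr Y^{2p-1}(J_YY+YJ_Y)\ge0$. So Proposition \ref{slow}(i) and (ii) give
\[
\cA\tr Y^{2p}\le C\Big(\frac pq+\frac{p^2}{q^2}\Big)\ell\,\tr\hat Y .
\]
Since $\chi$ is concave, $\cA F\le\chi'(V)\cA V\le o(1)\,\ell\,(F+N^{-D})$.

\medskip\noindent\textbf{Step 3. The remainder.}
Let $X'$ be an $e$-modification of $X$ with $V(X')\le1$; at the others $\DD_e^3F=0$. Let $Y'$ be the value of $Y$ at $X'$, let $\Gamma_e$ be the matrix attached to $Y$ at $X$, and let $b=Cq^8$ bound $\|\Gamma_e\|$. By Proposition \ref{slow}(iii) and Lemma \ref{word},
\[
|\DD_e^kV(X')|\le Cp^kb^{k-1}\omega_e',\qquad \omega_e':=\sum_Y\tr(\hat Y'\Gamma_e)\le Cb .
\]
The chain rule then gives $|\DD_e^3F(X')|\le Cp^3b^2\omega_e'$.

Next, $Y'=Y+\Gamma_e^{1/2}B\Gamma_e^{1/2}$ with $\|B\|\le Ch$. Expanding the power, and using Lemma \ref{word} and $hb=o(1/p)$, we get
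\[
\tr(Y'^{\,2p}\Gamma_e)\le\tr\big((|Y|+Chb)^{2p}\Gamma_e\big)\le C\tr(\hat Y\Gamma_e).
\]
The right side no longer depends on $X'$, so we can sum over $e$. Since $h\le q\Phi$,
\[
h\sum_eS_e\sup|\DD_e^3F|\le C\,q\Phi\cdot p^3q^{16}\cdot\frac{\ell}{q^{20}\Phi}\sum_Y\tr\hat Y=o(1)\,\ell\,(F+N^{-D}).
\]

By Lemma \ref{cum} and the three steps, $\frac d{dt}\E F\le\ell\,(\E F+2N^{-D})$. Since $\exp\int_0^{t_*}\ell\,dt\le N$, Gr\"onwall's inequality gives $\E F\le CN^{1-D}$ at time $t_*$. As $D$ is arbitrary, the proof is complete. \qed

\section{Extension to eigenvector equidistribution and local statistics}

By Remark \ref{trunc} we may assume \eqref{q} with $q$ an arbitrarily small power of $N$. The truncation changes $\E\zeta_{xy}^2$ by $O(N^{-D})$, which is negligible below. Constants may now depend on the fixed exponents.

\subsection{Proof of Theorem \ref{QUE}}

Take $z=E+\ii N^{-1+\varepsilon}$ and put $k:=N(1-t)=N/\ell$. We follow the interpolation only from the time $t_0$, where $k=k_0:=N^{\delta/8}$, to the time $t_*$, where $k=k_*\asymp N^\varepsilon$. Let $\vartheta:=k_*^{-1/50}$, and let $\varepsilon'>0$ be much smaller than $\varepsilon$.

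On this interval $\max(SK_t)_{xy}\asymp1/k$ by \eqref{Phi}. Apply Proposition \ref{main} with $t$ in place of $t_*$, using the two choices of $q$ from Section 5.1. With high probability,
\[
\Lambda\le\Psi:=N^{\varepsilon'}k^{-1/2},\qquad \|P-K\|+\|\Pi\|\le C\vartheta\ell .
\]
Summing \eqref{R} over $x$ gives $\sigma_2^2/(1-\sigma_2)\le N\cR$. So on vectors with sum zero, $K$ has norm at most $CN\cR\le C\vartheta\ell$.

For a matrix $A$ set $\|A\|_S^2:=\sum_a|A_{aa}|^2+\sum_{a\ne b}S_{ab}|A_{ab}|^2$. Let $A$ range over the four matrices $G_1fG_2$ with $G_1,G_2\in\{G,G^*\}$, and define
\[
\cQ:=\tr(f\im G\,f\im G),\qquad y:=|\tr fG|^2,\qquad v:=\ell^{-1}\sum_A\|A\|_S^2 .
\]
By the Ward identity, $\|A\|_{\HS}^2=\cQ/\eta_t^2$. We claim that
\begin{align}
\cA\cQ&\le C\ell\,(v+\Psi\cQ),\label{s1}\\
\cA y&\le C\ell\,(v+N^{\varepsilon'}\sqrt{yv}),\label{s2}\\
\cA v&\le C\ell\,\big(\vartheta v+\Psi\sqrt{v(y+\cQ)}+\Psi^2\cQ\big).\label{s3}
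\end{align}

In $\cA\cQ$, the terms with one derivative on each factor have the form $\tr A'\cS[A]$, where $A'$ is also one of the four matrices. They are bounded by $\|A'\|_S\|A\|_S$. The other terms are bounded by $C\|\Xi\|\,\|Gf(\im G)^{1/2}\|_{\HS}^2\le C\Psi\ell\cQ$. This proves \eqref{s1}.

With $A=GfG$, we have $|\cA\tr fG|=|\tr\Xi A|\le C\Psi\sqrt N\|A\|_S$ and $\E'|\nabla\tr fG|^2\le2\|A\|_S^2$. This proves \eqref{s2}.

For \eqref{s3} we use
\[
\cA A=G_1\cS[A]G_2+G_1\Xi_1A+A\,\Xi_2G_2,\qquad \Xi_1,\Xi_2\in\{\Xi,\Xi^*\}.
\]
The last two terms have $\|\cdot\|_S$-norm at most $C\sqrt\ell\,\Psi\|A\|_{\HS}$. By \eqref{b2}, $\E'\|\nabla A\|_S^2\le C\Psi^2\|A\|_{\HS}^2$. For the first term, write $\cS[A]=g+B$, where $g$ is the diagonal part and $B_{ab}=\tau_{ab}A_{ba}$. Then $\|g\|\le\|A\|_S$ and $\sum_ag_a=\tr A$.

The diagonal of $G_1gG_2$ is one of $Pg$, $P^\top g$, $\Pi g$, $\bar\Pi g$. In the first two cases $|\tr A|\le C\ell\sqrt y$. So in all cases this diagonal has norm at most $C\vartheta\ell\|A\|_S+C\ell^2\sqrt{y/N}$.

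For the remaining parts, \eqref{b1} and \eqref{b2} give, for any matrix $B'$,
\[
\sum_{a,b}S_{ab}|(G_1B')_{ab}|^2\le C\Psi\ell\|B'\|_{\HS}^2,\qquad \sum_a|(G_1B')_{aa}|^2\le C\ell\|B'\|_{\HS}^2 .
\]
We have $\|gG_2\|_{\HS}^2\le C\ell\|A\|_S^2$. Applying \eqref{b2} to each row of $B$ gives $\|BG_2\|_{\HS}^2\le C\Psi\ell\|A\|_S^2$. Thus the remaining parts have $\|\cdot\|_S$-norm at most $C\sqrt\Psi\,\ell\|A\|_S\le C\vartheta\ell\|A\|_S$. Since $\ell^{-1}$ is decreasing in $t$, \eqref{s3} follows.

Let $V:=\cQ+y+k_*^{1/2}v$. By \eqref{s1}--\eqref{s3}, $\cA V\le C\vartheta\ell V$ with high probability, and $\int\vartheta\ell\,dt\le\vartheta\log N=o(1)$. At time $t_0$, the assumptions on $f$ give $\cQ+y+|A_{ab}|\le C\Psi^2$, so that $V\le N^{C\varepsilon'}k_0^{-1/2}$.

The entries of $G$ are bounded and $\|f\|_1\le2$, so $|\DD_e^3V|\le Ck_0^{3/2}$ at all modifications. The remainder in Lemma \ref{cum}, integrated over a time at most $k_0/N$, is therefore bounded by $Chk_0^{5/2}\le k_0^{-1/2}$. On the exceptional events all quantities are at most $N^C$. Gr\"onwall's inequality now gives $\E\cQ\le N^{C\varepsilon'-\delta/16}$ at time $t_*$. By spectral decomposition, the sum in Theorem \ref{QUE} is at most $4(N\eta)^2\cQ$. \qed

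\subsection{Proof of Theorem \ref{univ}}

Let $H^{\mathrm G}$ be an independent GOE or GUE matrix, normalized so that its variance profile is stochastic. Put
\[
H_s:=\sqrt{1-s}\,H+\sqrt s\,H^{\mathrm G},\qquad 0\le s\le s_*:=N^{-1+\varepsilon},
\]
where $\varepsilon>0$ will be chosen last. The profile of $H_s$ has the same eigenvectors as $S$, and its resistance is at most $C\cR$. So the preceding results apply to $H_s$, with $\kappa/2$ and $\delta/2$ in place of $\kappa$ and $\delta$.

We use the following case of \cite[Theorem 2.2]{LSY}, which holds in both symmetry classes. Let $B$ be deterministic with $\|B\|\le N^C$, and suppose that
\[
c\le N^{-1}\im\tr(B-E'-\ii\eta)^{-1}\le C\qquad\text{for }|E'-E|\le c,\quad N^{-1+\varepsilon/2}\le\eta\le10 .
\]
Then the correlation functions of $B+\sqrt{s_*}H^{\mathrm G}$ at $E$, rescaled by the density at $E$ of the corresponding free convolution, converge to those of the Gaussian ensemble. By Theorem \ref{local}, $B=\sqrt{1-s_*}H$ satisfies the hypothesis with high probability. The subordination equation and the same theorem show that the density is $\varrho(E)+o(1)$. So Theorem \ref{univ} holds for $H_{s_*}$, and it remains to compare $H_{s_*}$ with $H$.

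It suffices to compare expectations of products of $n$ statistics $\tr\varphi_j(N(H_s-E))$, with $\varphi_j\in C_c^\infty(\mathbb R)$. From now on $G(z):=(H_s-z)^{-1}$. By the Helffer--Sj\"ostrand formula with almost analytic extensions of high order, it is enough to prove
\begin{equation}\label{comp}
|\E F(H_{s_*})-\E F(H)|\le N^{-c}\omega^{-C},\qquad F:=\prod_{j=1}^nN^{-1}\tr G(z_j),
\end{equation}
for $|z_j-E|\le C/N$, where $\omega:=\min\{1,\min_jN|\im z_j|\}$. We write $\lesssim$ for inequalities up to a factor $CN^{C\varepsilon}\omega^{-C}$, where the exponents depend only on $n$.

Let $z$ be such a point and $z_0=E+\ii N^{-1+\varepsilon}$. We have $|\lambda-z_0|\lesssim|\lambda-z|$ for real $\lambda$. Theorem \ref{local} at $z_0$ and the resolvent identity thus give, with high probability,
\begin{equation}\label{micro}
|G_{xy}(z)|\lesssim1,\qquad \|G(z)e_x\|^2\lesssim N .
\end{equation}
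By \eqref{mod} at $z_0$, the same holds at all modifications. Hence $|\DD_e^3F|\lesssim1$.

We differentiate $\E F(H_s)$ in $s$, treating $H$ as in Lemma \ref{cum} and $H^{\mathrm G}$ by Gaussian integration by parts. The remainder is $\lesssim N^{1-\delta/2}$. Let $f_a:=s_a-1/N$. Up to errors $\lesssim N^{1-\delta}$ and factors $\lesssim1$, the second-order terms are
\[
\sum_aA'_{aa}\tr f_aA\qquad\text{and, in the real case,}\qquad\sum_a(A'f_aA)_{aa},
\]
where $A,A'\in\{G(z_j),\,N^{-1}G(z_j)^2\}$. Cauchy's formula expresses $G^2$ through $G$. So it is enough to show that, for $f=f_a$ and $z,z'$ as above,
\begin{equation}\label{goal}
\E|\tr fG(z)|+\E|(G(z')fG(z))_{aa}|\lesssim N^{-\alpha/2},\qquad \alpha:=\delta/400 .
\end{equation}
Indeed, the derivative is then $\lesssim N^{1-\alpha/2}$, and integration over $s\le s_*$ gives \eqref{comp} for small $\varepsilon$.

Let $\eta_1:=N^{-1+\alpha}$ and $\eta_2:=N^{-1+2\alpha}$. Let $\mathsf P$ be the spectral projection of $H_s$ on $[E-\eta_2,E+\eta_2]$, and set
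\[
G^\circ(z):=\mathsf P\big(G(z)-G(E+\ii\eta_1)\big).
\]
By spectral decomposition, the entries of $(1-\mathsf P)(G(z)-G(E+\ii\eta_1))$ are at most $C(\eta_1/\eta_2)\max_x\im G_{xx}(E+\ii\eta_2)$. So Theorem \ref{local} shows that, with high probability, the entries of
\[
G(z)-\fm(E+\ii\eta_1)-G^\circ(z)
\]
are $\lesssim N^{-\alpha/2}$. In view of \eqref{micro} and the properties of $f$, we may therefore replace $G$ by $G^\circ$ in \eqref{goal}.

Now $\|G^\circ\|\lesssim N$ and $\|G^\circ e_a\|^2\lesssim N$, and $\mathsf P$ has rank at most $CN^{2\alpha}$. Both expressions in \eqref{goal} are thus $\lesssim N^{1+2\alpha}\,\E\|\mathsf Pf\mathsf P\|$. By Theorem \ref{QUE}, this is at most $N^{5\alpha-\delta/64}\le N^{-\alpha}$. \qed

\appendix
\section{Proof of Lemma \ref{gap}}

Let $G^{(x)}$ be the resolvent of $X=\sqrt tH$ with row and column $x$ removed. It is independent of row $x$ of $H$. For $i,j,y\ne x$, with sums avoiding $x$,
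\begin{gather*}
G^{(x)}_{ij}=G_{ij}-\frac{G_{ix}G_{xj}}{G_{xx}},\qquad G_{xy}=-G_{xx}\sum_iX_{xi}G^{(x)}_{iy},\\
\frac1{G_{xx}}=X_{xx}-z_t-\sum_{i,j}X_{xi}G^{(x)}_{ij}X_{jx}.
\end{gather*}
On $\cG_t$, the first identity gives $\sum_iS_{xi}|G^{(x)}_{iy}|^2\le C(q\beta)^2$ for all $y\ne x$.

Condition on $G^{(x)}$. Apply Hoeffding's inequality to the linear sum and the Hanson--Wright inequality to the quadratic one. Outside an event of probability $N^{-D}$, each sum differs from its conditional mean by at most $C_Dq^2\log N$ times the $\ell^2$-norm of its coefficients in the variables $\zeta_{xi}$. On $\cG_t$ these deviations are therefore at most $\varepsilon_1:=C_Dq^3\beta\log N$.

This gives $|G_{xy}|\le C\varepsilon_1$ for $x\ne y$. With $g_x:=G_{xx}-m$, it also gives
\[
\frac1{G_{xx}}=\frac1m-t(Sg)_x+O(\varepsilon_1+\Psi^2),\qquad\text{hence}\qquad\|(1-tm^2S)g\|_\infty\le C(\varepsilon_1+\Psi^2).
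\]
The matrix $B=(1+tm^2S)/2$ has norm at most $1$ on $\ell^\infty$ and, by \eqref{stab}, at most $1-c$ on $\ell^2$. So $B^n$ has norm at most $\min\{1,\sqrt N(1-c)^n\}$ on $\ell^\infty$. Thus $(1-tm^2S)^{-1}=\frac12\sum_{n\ge0}B^n$ has norm at most $C\log N$ on $\ell^\infty$. We conclude that
\[
\Lambda\le C(\varepsilon_1+\Psi^2)\log N\le C_Dq^4\beta+C\Psi^2\log N=o(\Psi).\qquad\qed
\]

\end{document}
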